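\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Remark}[Proposition]{Remark}

\def\phantomsubsection#1{\vspace{2mm}\noindent{\bf #1.}}

\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\af{{\mathbf a}}
\def\hom{\operatorname{Hom}}
\def\ext{\operatorname{Ext}}
\def\End{\operatorname{End}}
\def\on{{\operatorname{on}}}
\def\out{{\operatorname{out}}}
\def\la{{\lambda}}
\def\La{{\Lambda}}
\def\De{{\Delta}}
\def\al{{\alpha}}
\def\be{{\beta}}
\def\ga{{\gamma}}
\def\wt{\widetilde}

\begin{document}

\title[Exceptional modules in category $\cO$]{Exceptional modules in
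category $\cO$ and linear complexes over Khovanov's diagram algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the exceptional modules in all integral blocks of category $\cO$
for a simply laced semisimple Lie algebra: they are the twisted Verma modules.
This fails for other types, but a modified characterisation holds in every type.
As applications, we classify the exceptional linear complexes over the
quasi-hereditary covers of generalised Khovanov algebras, and show in
types $ADE$ that every invertible linear complex of Soergel bimodules comes
from a Mikado braid.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In \cite{BS2}, Brundan and Stroppel used projective functors to build a linear
projective resolution of each cell module over the diagram algebra $K_\La$, and
deduced that this algebra is Koszul. Complexes of the same functors give a braid
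group action on the derived category, which carries these resolutions to many
other exceptional objects. Here an object is {\em exceptional} if its
endomorphisms are scalars and it has no self-extensions in any non-zero degree.
One would like to know which exceptional objects, and which derived symmetries,
are accounted for by braids.

In this article we answer this for linear complexes. By Koszul duality, that is
a question about modules in a singular block of category $\cO$, and we treat all
integral blocks at once. Let $\g$ be a complex semisimple Lie algebra. A
{\em twisted Verma module} is the image of a Verma module under one of the
twisting functors $T_x$ attached to elements of the Weyl group. In regular
blocks, these modules correspond to the principal series representations of the
complex group; see \cite{AL, I}.

\begin{Theorem}\label{main}
Let $M \in \cO$ be a module with integral weights such that $\End_\cO(M) = \C$.
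The following are equivalent:
\begin{itemize}
\item[(i)] $M$ is a twisted Verma module;
\item[(ii)] $\ext^2_\cO(M, E \otimes M) = 0$ for all finite dimensional
$\g$-modules $E$.
\end{itemize}
If $\g$ is simply laced, they are also equivalent to each of the following:
\begin{itemize}
\item[(iii)] $M$ is exceptional;
\item[(iv)] $\ext^2_\cO(M,M) = 0$.
\end{itemize}
\end{Theorem}

Apart from a few small cases, the blocks of $\cO$ have wild representation type.
Nevertheless, in types $ADE$, a single vanishing condition picks out an explicit
finite list from among the modules with trivial endomorphism ring. The
restriction on the type cannot be dropped; see Remark~\ref{sharp}. We give
three applications.

\phantomsubsection{Linear complexes over $K_\La$}
Let $\La$ be a block of weights with $r$ $\vee$'s and $(n-r)$ $\wedge$'s. We
parametrise the exceptional linear complexes of projective $K_\La$-modules by
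acyclic orientations of certain bipartite graphs. Up to shift, they are as
numerous as the positroid cells in the Grassmannian of $r$-planes in $\C^n$.

\phantomsubsection{Derived autoequivalences}
In any type, a derived autoequivalence of the principal block that commutes with
projective functors and takes the dominant Verma module to a module agrees on
projectives with some $T_x T_y$.

\phantomsubsection{Invertible complexes of Soergel bimodules}
The Rouquier complex of a Mikado braid is invertible and, by \cite{G}, linear.
We prove in types $ADE$ that no other complex of Soergel bimodules has these two
properties.

\vspace{2mm}
The closest earlier result that we know is due to Hille and Ploog \cite{HP}, who
classified the exceptional modules over the Auslander algebra of $\C[x]/(x^n)$.
This is the Koszul dual of $K_\La$ when $r=1$. Our proof has two halves. In the
first, we ignore modules of small Gelfand-Kirillov dimension and untwist $M$ one
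simple reflection at a time. This is modelled on the descent arguments used by
Brav and Thomas \cite{BT} and Jensen \cite{Je} to study braid group actions. In
the second, we recover what was ignored by deforming $M$ and localising at prime
ideals of height one and two. Reduction to height one is a familiar method; see
\cite{AJS, F}.

Our results stop short of determining the derived Picard group of $K_\La$ or of a
block of $\cO$. In particular, we do not prove that an arbitrary invertible
complex of Soergel bimodules comes from a braid. The deformation argument needs
a module which is free over the base ring, and it does not apply to general
complexes.

\vspace{2mm}
\noindent
{\em Notation.}
The ground field is $\C$. Let $\h$, $\Phi = \Phi^+ \sqcup \Phi^-$ and $W$ be the
Cartan subalgebra, root system and Weyl group of $\g$, let $w_0$ be the longest
element, and set $w \cdot \la := w(\la+\rho)-\rho$. We write
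$\De(\la), \nabla(\la), L(\la), P(\la)$ and $I(\la)$ for the Verma, dual Verma,
irreducible, indecomposable projective and indecomposable injective modules.
Fix an integral weight $\mu$ with $\mu+\rho$ dominant, let $\cO_\mu$ be its
block, and set $\mu_- := w_0 \cdot \mu$. Thus $\De(\mu)$ is projective,
$\De(\mu_-)$ is irreducible, and $P(\mu_-)$ is the only indecomposable in
$\cO_\mu$ that is both projective and injective. We use \cite{H} for basic facts
about $\cO$.

\section{Twisting functors and small modules}

\phantomsubsection{Twisting functors}
For a simple reflection $s$, a module is {\em $s$-finite} if it is locally finite
over the corresponding copy of $\mathfrak{sl}_2$. An irreducible module in
$\cO_\mu$ is $s$-finite for some $s$ if and only if it is not $L(\mu_-)$.
We write $T_x$ for the {\em derived} twisting functor on $D^b(\cO_\mu)$. The
following properties can be found in \cite{AL, AS, MS, CM}.
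\begin{itemize}
\item[(T1)] Each $T_x$ is an equivalence, it commutes with projective functors,
and $T_x T_y \cong T_{xy}$ if $\ell(xy) = \ell(x)+\ell(y)$.
\item[(T2)] For a module $M$, the cohomology of $T_s M$ lies in degrees $-1$ and
$0$, and $H^{-1}(T_s M)$ is isomorphic to the largest $s$-finite submodule of
$M$. Dually, the cohomology of $T_s^{-1} M$ lies in degrees $0$ and $1$, and
$H^1(T_s^{-1}M)$ is isomorphic to the largest $s$-finite quotient of $M$.
\item[(T3)] The object $M^x(\la) := T_x \De(x^{-1}\cdot\la)$ is a module with the
same character as $\De(\la)$. Moreover $M^{w_0}(\la) \cong \nabla(\la)$ and
$T_y \De(\mu) \cong \De(y\cdot\mu)$.
\end{itemize}
The $M^x(\la)$ are the twisted Verma modules. By (T3), those in $\cO_\mu$ are
the objects $N = T_x T_y \De(\mu)$ for $x,y \in W$. As $\De(\mu)$ is projective,
(T1) gives
\begin{equation}\label{easy}
\End(N) = \C, \qquad \ext^i(N, \theta N) = 0
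\end{equation}
for all $i > 0$ and all projective functors $\theta$.

\phantomsubsection{The principal block}
Abbreviate $L(z \cdot 0), P(z\cdot 0)$ and $I(z \cdot 0)$ to $L_z, P_z$ and
$I_z$. Let $\theta_z$ be the indecomposable projective endofunctor of $\cO_0$
with $\theta_z \De(0) \cong P_z$; it is biadjoint to $\theta_{z^{-1}}$. Let $\af$
be Lusztig's function on $W$. By work of Joseph and Lusztig, $L_z$ has
Gelfand-Kirillov dimension $|\Phi^+| - \af(w_0 z)$. We need three further known
results, the first two from \cite{M} and the third from \cite{KMM}.
\begin{itemize}
\item[(O1)] The projective dimension of $I_z$ is $2\af(w_0 z)$, and that of the
tilting module $\theta_z L_{w_0}$ is $\af(w_0 z)$. By duality, these are also the
injective dimensions of $P_z$ and $\theta_z L_{w_0}$.
\item[(O2)] If $u$ is the Duflo involution in the right cell of $y$, then
$\theta_y L_u$ has head and socle isomorphic to $L_y$.
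\item[(O3)] The block $\cO_0$ is Auslander regular: the $j$th term of the minimal
injective resolution of a projective module has projective dimension at most $j$.
\end{itemize}

\phantomsubsection{Small modules}
We call a module {\em small} if its Gelfand-Kirillov dimension is at most
$|\Phi^+|-2$. Let
$$
J := \{z \in W \:|\: \af(w_0 z) \leq 1\},
$$
so that $L_z$ is small exactly when $z \notin J$. The set $J$ is closed under
inversion and upward closed in the two-sided Kazhdan-Lusztig order. Hence, for
$z \in J$, the composition of $\theta_z$ on either side with a projective
endofunctor of $\cO_0$ is a direct sum of $\theta_{z'}$'s with $z' \in J$. Also
$\theta_z L_y \neq 0$ forces $z \leq y$ in the two-sided order, while
$\theta_{y^{-1}} L_y \neq 0$. So a module in $\cO_0$ is small if and only if it
is annihilated by $\theta_J := \bigoplus_{z \in J} \theta_z$.

Let $\theta^{\out}:\cO_\mu \rightarrow \cO_0$ and
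$\theta^{\on}:\cO_0 \rightarrow \cO_\mu$ be the biadjoint translation functors.
Neither increases Gelfand-Kirillov dimension, and $\theta^{\on}\theta^{\out}$ is
a direct sum of copies of the identity. Therefore $M \in \cO_\mu$ is small if and
only if $\theta_J \theta^{\out} M = 0$. In particular, the self-adjoint
projective functor
\begin{equation}
\Theta := \theta^{\on}\, \theta_J\, \theta^{\out}:\cO_\mu \rightarrow \cO_\mu
\end{equation}
annihilates small modules.

\begin{Lemma}\label{facts}
The following hold in $\cO_\mu$.
\begin{itemize}
\item[(i)] $\ext^i(M, \Theta M') = 0$ for all $M, M'$ and $i > 2$.
\item[(ii)] If $L$ and $L'$ are irreducible, $s$-finite for the same $s$, and
not small, then $L$ embeds into $\Theta L'$.
\item[(iii)] If $L$ is small then $\ext^i(L, \De(\mu)) = 0$ for $i \leq 2$.
\item[(iv)] If $Y$ is a submodule of a projective module then
$H^{-i}(T_{w_0} Y)$ is small for all $i > 0$.
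\end{itemize}
\end{Lemma}

\begin{proof}
(i) For a projective $P \in \cO_0$, the module $\theta_J P$ is a direct sum of
$P_z$'s with $z \in J$, so it has injective dimension at most two by (O1). Hence
$\ext^i(\theta_J X, P) = 0$ for all $X \in \cO_0$ and $i>2$. Since $\cO_0$ has
finite global dimension, $\theta_J X$ has projective dimension at most two. The
same is then true of $\Theta M$, and (i) follows by adjunction.

(ii) Write $L = \theta^{\on} L_y$ and $L' = \theta^{\on} L_{y'}$. Then
$y,y' \in J$. By adjunction, $L_y$ is a quotient of $\theta^{\out} L$ and
$L_{y'}$ is a submodule of $\theta^{\out} L'$. So both are $s$-finite, that is,
$sy > y$ and $sy' > y'$, and it is enough to embed $L_y$ into $\theta_J L_{y'}$.

The elements $y w_0$ and $y' w_0$ have $\af$-value one and have $s$ as a left
descent. The elements of $\af$-value one are the non-identity elements with a
unique reduced expression, and those starting with $s$ form a right cell
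\cite[$\S$3]{L}. Multiplication by $w_0$ permutes right cells, so $y$ and $y'$
lie in one right cell. Let $u$ be its Duflo involution. By (O2) and adjunction,
$L_u$ embeds into $\theta_{(y')^{-1}} L_{y'}$. Hence
$$
L_y \hookrightarrow \theta_y L_u \hookrightarrow \theta_y \theta_{(y')^{-1}} L_{y'}.
$$
The last functor is a direct sum of $\theta_z$'s with $z \in J$, which gives (ii).

(iii) We have
$\ext^i(L,\De(\mu)) \cong \ext^i(\theta^{\out} L, \De(0))$. By (O1) and (O3), no
$I_z$ with $z \notin J$ occurs before the fourth degree of the minimal injective
resolution of $\De(0)$.

(iv) Applying $\theta^{\out}$, we may assume that $\mu = 0$. By (T1) and (T3),
$T_{w_0} \theta_z L_{w_0} \cong \theta_z \nabla(0) \cong I_z$. So, if $Y$ is a
submodule of the projective $P$ and $i > 0$, then
$$
[H^{-i}(T_{w_0} Y):L_z] = \dim \ext^i(Y, \theta_z L_{w_0})
= \dim \ext^{i+1}(P/Y, \theta_z L_{w_0}).
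$$
This is zero for $z \in J$ by (O1).
\end{proof}

\phantomsubsection{Two quotient categories}
Identify $\cO_\mu$ with the category of finite dimensional modules over a basic
algebra $A$. Let $e \in A$ be the sum of the primitive idempotents belonging to
the irreducible modules that are not small, and let $f$ be the one belonging to
$L(\mu_-)$. Multiplication by these idempotents gives Verdier quotient functors
$$
D^b(\cO_\mu) \stackrel{e}{\longrightarrow} D^b(eAe)
\stackrel{f}{\longrightarrow} D^b(fAf).
$$
For $X \in D^b(\cO_\mu)$, we have $eX = 0$ if and only if
$\theta_J\theta^{\out} X = 0$, and $fX = 0$ if and only if
$\theta_{w_0} \theta^{\out} X = 0$. It follows using (T1) that $\Theta$ and all
$T_x^{\pm 1}$ descend to both quotients. We keep the same names for the induced
functors. By (T2), $T_x$ preserves $D^{\leq 0}(eAe)$ and $T_x^{-1}$ preserves
$D^{\geq 0}(eAe)$.

\begin{Lemma}\label{rigid}
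If $N$ is a twisted Verma module then $\ext^1_{eAe}(eN,eN) = 0$.
\end{Lemma}

\begin{proof}
Twisting functors are autoequivalences of $D^b(eAe)$, so we may take
$N = \De(\mu)$. Let $I^\bullet$ be its minimal injective resolution. By
Lemma~\ref{facts}(iii), the socle of $I^j$ has no small constituent for
$j \leq 2$. For these $j$, therefore, $eI^j$ is an injective $eAe$-module and
$\hom_A(N,I^j) \cong \hom_{eAe}(eN,eI^j)$. Thus
$\ext^1_{eAe}(eN,eN) \cong \ext^1_A(N,N) = 0$.
\end{proof}

\section{Classification modulo small modules}

\phantomsubsection{Nondegenerate objects}
We say that $X \in D^b(\cO_\mu)$ is {\em nondegenerate} if the map
$$
\hom_{D^b(\cO_\mu)}(X, \Theta X) \rightarrow \hom_{D^b(fAf)}(fX, f\Theta X)
$$
is injective. By (T1), this property is preserved by every $T_x^{\pm 1}$. The
socle of the projective module $\Theta \De(\mu)$ is a sum of copies of
$L(\mu_-)$, so $\De(\mu)$ is nondegenerate. Hence all twisted Verma modules are
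nondegenerate.

Since $\Theta$ is self-adjoint and annihilates small modules, there are no
non-zero morphisms from a complex with small cohomology to $\Theta X$.
Consequently,
\begin{equation}\label{same}
\hom_{D^b(\cO_\mu)}(X,\Theta X) \cong \hom_{D^b(eAe)}(eX, \Theta eX).
\end{equation}
In the rest of the section, an object of $D^b(eAe)$ is called a {\em module} if
its cohomology is concentrated in degree zero.

\begin{Lemma}\label{dichotomy}
Suppose that $X \in D^b(\cO_\mu)$ and that $eX$ is a module. Let $s$ be a simple
reflection.
\begin{itemize}
\item[(i)] $T_s eX$ fails to be a module if and only if $eX$ has a submodule
$eL \neq 0$ with $L$ irreducible and $s$-finite. The same is true for
$T_s^{-1} eX$ with ``quotient'' in place of ``submodule''.
\item[(ii)] If $X$ is nondegenerate then at least one of $T_s eX$ and
$T_s^{-1} eX$ is a module.
\end{itemize}
\end{Lemma}

\begin{proof}
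(i) Let $Z$ be the largest $s$-finite submodule of $H^0(X)$. By (T2),
$H^{-1}(T_s eX) \cong eZ$. If this is non-zero, any irreducible submodule of it
has the required form. Conversely, $H^{-1} \circ T_s$ is a left exact functor on
$eAe$-modules which takes such an $eL$ to $eL$. The second statement is dual.

(ii) Suppose that neither is a module. By (i), $eX$ has a quotient $eL$ and a
submodule $eL'$, where $L$ and $L'$ are irreducible, $s$-finite and not small.
Using Lemma~\ref{facts}(ii) and the exactness of $\Theta$, we get a non-zero
composition
$$
eX \twoheadrightarrow eL \hookrightarrow \Theta eL' \hookrightarrow \Theta eX.
$$
It is annihilated by $f$, because $fL = 0$. In view of (\ref{same}), this
contradicts nondegeneracy.
\end{proof}

\phantomsubsection{Untwisting}
The dichotomy just proved lets us remove twists from a nondegenerate module
until a Verma module remains.

\begin{Theorem}\label{untwist}
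If $M \in \cO_\mu$ is nondegenerate and has the same character as $\De(\la)$,
then $eM \cong eM^x(\la)$ for some $x \in W$.
\end{Theorem}

\begin{proof}
Choose $x \in W$ of maximal length such that $U := T_x^{-1} eM$ is a module. Set
$\nu := x^{-1}\cdot\la$. We must show that $U \cong e\De(\nu)$.

\vspace{1mm}
\noindent
{\em Step one: $T_s U$ is a module for every simple reflection $s$.}
If $xs > x$ then $T_s^{-1} U \cong T_{xs}^{-1} eM$ is not a module, by the choice
of $x$. So $T_s U$ is a module, by Lemma~\ref{dichotomy}(ii) applied to the
nondegenerate object $T_x^{-1} M$. If $xs < x$ then
$T_s U \cong T_{xs}^{-1} eM$ lies in both $D^{\leq 0}(eAe)$ and $D^{\geq 0}(eAe)$.

\vspace{1mm}
\noindent
{\em Step two: $T_w U$ is a module for every $w \in W$.}
By step one and Lemma~\ref{dichotomy}(i), the socle of $U$ is a sum of copies of
$eL(\mu_-)$. So $U$ embeds into $eP$, where $P$ is a sum of copies of the
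projective module $P(\mu_-) = I(\mu_-)$. The $A$-submodule $Y$ of $P$ generated
by $U$ satisfies $eY = U$. Lemma~\ref{facts}(iv) now shows that $T_{w_0} U$ is a
module. For any $w$, the object $T_w U \cong T_{w_0 w^{-1}}^{-1} T_{w_0} U$
therefore lies in both $D^{\leq 0}(eAe)$ and $D^{\geq 0}(eAe)$.

\vspace{1mm}
\noindent
{\em Step three: $U \cong e\De(\nu)$.}
By (T3), $T_w$ acts on the Grothendieck group by sending $[\De(\xi)]$ to
$[\De(w\cdot\xi)]$. In particular $[U] = [e\De(\nu)]$. Take $w$ with
$w\cdot\nu = \mu_-$. Then $T_w U$ and $T_w e\De(\nu)$ are both modules with the
same class as the irreducible module $eL(\mu_-)$. So they are isomorphic, and it
remains to apply $T_w^{-1}$.
\end{proof}

\section{Deformation}

\phantomsubsection{The deformed block}
Let $R$ be the completion of $S(\h)$ at the ideal generated by $\h$, with field of
fractions $Q$. For a prime ideal $\p$ of $R$, let $\kappa(\p)$ be its residue
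field and let
$$
\Phi_\p := \{\al \in \Phi\:|\:\al^\vee \in \p\}.
$$
This is a root system whose rank is at most the height of $\p$. We use the
deformation of $\cO_\mu$ over $R$ in which $h \in \h$ acts on the $\nu$-weight
space as $\nu(h)+h \in R$. The following facts are standard; see \cite{So, F}.
\begin{itemize}
\item[(D1)] The deformed block is the category of finitely generated modules over
an $R$-algebra $\wt A$, free of finite rank, with $\wt A \otimes_R \C \cong A$.
We lift $e$ and $f$ to idempotents of $\wt A$.
\item[(D2)] The finitely generated modules over $\wt A \otimes_R \kappa(\p)$ form
a sum of blocks of category $\cO$ over the field $\kappa(\p)$, with integral root
system $\Phi_\p$. In particular $\wt A \otimes_R Q$ is semisimple, and its
irreducible modules are Verma modules.
\item[(D3)] Projective functors lift to exact $R$-linear functors, compatibly with
adjunctions and base change.
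\end{itemize}

A {\em lift} of an $A$-module $M$ is an $\wt A$-module $\wt M$, free of finite
rank over $R$, with $\wt M \otimes_R \C \cong M$. As $R$ is complete, obstruction
theory shows that a lift exists if $\ext^2(M,M) = 0$, and that any two lifts are
isomorphic if $\ext^1(M,M) = 0$. The same is true for $eAe$-modules.

Given lifts of $M$ and $M'$, the object $R\hom_{\wt A}(\wt M, \wt M')$ is
represented by a bounded complex of finite free $R$-modules whose differentials
vanish modulo the maximal ideal. We call this the {\em minimal complex}. Its
$i$th term has rank $\dim \ext^i(M,M')$, so
\begin{equation}\label{semi}
\dim_{\kappa(\p)} \ext^i\big(\wt M \otimes_R \kappa(\p),
\wt M' \otimes_R \kappa(\p)\big) \leq \dim \ext^i(M,M').
\end{equation}
Note also that $\hom_{\wt A}(\wt M, \wt M')$ is the kernel of a map between finite
free $R$-modules. It is therefore reflexive, so it is the intersection of its
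localisations at the primes of height one.

\begin{Proposition}\label{extend}
Suppose that $M \in \cO_\mu$ has a lift, and that $eM \cong eN$ for a twisted
Verma module $N$. Then $M \cong N$.
\end{Proposition}

\begin{proof}
Let $\q$ be a prime of height at most one. By (D2), an irreducible module over
$\wt A \otimes_R \kappa(\q)$ has the same character as either $\De(\la)$ or
$\De(\la)/\De(s_\al\cdot\la)$, where $\al \in \Phi_\q$ and $s_\al\cdot\la < \la$.
From their characters, these two modules have Gelfand-Kirillov dimensions
$|\Phi^+|$ and $|\Phi^+|-1$, so they are not small. Thus $e$ annihilates no
irreducible $\wt A_\q$-module, and it defines a Morita equivalence between
$\wt A_\q$ and $e\wt A_\q e$.

By (\ref{easy}), $N$ has a lift $\wt N$. The map
$$
\hom_{\wt A}(\wt M, \wt N) \rightarrow \hom_{e\wt Ae}(e\wt M, e\wt N)
$$
of reflexive $R$-modules is an isomorphism at each prime of height one, hence is
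an isomorphism. The same holds for any other ordered pair taken from $\wt M$ and
$\wt N$. Now $e\wt M$ and $e\wt N$ are two lifts of $eN$, so they are isomorphic
by Lemma~\ref{rigid}. Therefore $\wt M \cong \wt N$.
\end{proof}

\phantomsubsection{Lattices and their signs}
Fix $\la \in W\cdot\mu$. Let $\wt\De(\la) \subseteq \wt\nabla(\la)$ be the
deformed Verma and dual Verma modules, and $V := \wt\De(\la) \otimes_R Q$. By a
{\em lattice} we mean an $\wt A$-submodule $\wt M$ of $V$ which is free of finite
rank over $R$ and has the same $\la$-weight space as $\wt\De(\la)$. Any lift
whose generic fibre is isomorphic to $V$ is isomorphic to a unique lattice. The
universal properties of Verma and dual Verma modules give
$$
\wt\De(\la) \subseteq \wt M \subseteq \wt\nabla(\la).
$$
Set
$$
\Phi_\la^+ := \{\al \in \Phi^+\:|\:\langle\la+\rho,\al^\vee\rangle > 0\}.
$$
By the Shapovalov determinant formula, the localisation of
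$\wt\nabla(\la)/\wt\De(\la)$ at a prime $\q$ of height one is zero unless
$\q = (\al^\vee)$ for some $\al \in \Phi^+_\la$. In that case it is the Verma
module of highest weight $s_\al\cdot\la$ over $\kappa(\q)$, which is irreducible.
Hence
\begin{equation}\label{heightone}
\wt M_\q = \wt\De(\la)_\q \quad\text{or}\quad \wt M_\q = \wt\nabla(\la)_\q
\end{equation}
for every $\q$ of height one. Define
$$
S(\wt M) := \big\{\al \in \Phi_\la^+\:\big|\:
\wt M_{(\al^\vee)} = \wt\nabla(\la)_{(\al^\vee)}\big\}.
$$
For any prime $\p \neq 0$, the free module $\wt M_\p$ is the intersection of the
$\wt M_\q$ over the primes $\q \subseteq \p$ of height one. So it is determined by
$S(\wt M) \cap \Phi_\p$. Duality replaces $S(\wt M)$ by its complement in
$\Phi_\la^+$.

\begin{Lemma}\label{signs}
The module $M^x(\la)$ lifts to a unique lattice $\wt M^x(\la)$, and
$S(\wt M^x(\la)) = \Phi_\la^+ \cap x\Phi^-$.
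\end{Lemma}

\begin{proof}
Uniqueness follows from (\ref{easy}). The rest is the argument of
\cite[$\S\S$6--7]{AL}, carried out over $R$. We obtain $\wt M^x(\la)$ by applying
the twisting functor for $x$ to the deformed Verma module of highest weight
$\nu := x^{-1}\cdot\la$ on whose generator $h$ acts as $\nu(h)+x(h)$. We use
induction on length, the case $x = 1$ being clear.

Suppose that $xs > x$, let $\al$ be the simple root of $s$, and set
$\be := x\al \in \Phi^+$. The twist by $s$ of a Verma module of highest weight
$s\cdot\nu$ is parabolically induced from the dual Verma module of highest weight
$\nu$ for the Levi subalgebra of $s$. By a calculation in $\mathfrak{sl}_2$, it
contains the deformed Verma module of highest weight $\nu$ with quotient zero if
$\langle\nu+\rho,\al^\vee\rangle \leq 0$. Otherwise the quotient is a deformed
Verma module of highest weight $s\cdot\nu$ reduced modulo $\be^\vee$. Now apply
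the twisting functor for $x$, for which all these modules are acyclic. As
$\langle\nu+\rho,\al^\vee\rangle = \langle\la+\rho,\be^\vee\rangle$, we get an
inclusion of lattices $\wt M^x(\la) \subseteq \wt M^{xs}(\la)$ which is an
equality if $\be \notin \Phi^+_\la$, and otherwise has a non-zero cokernel that
is free over $R/(\be^\vee)$. Since
$\Phi^+ \cap xs\Phi^- = (\Phi^+ \cap x\Phi^-) \sqcup \{\be\}$, the induction step
follows.
\end{proof}

\begin{Corollary}\label{count}
The isomorphism classes of twisted Verma modules with the character of $\De(\la)$
are in bijection with the regions of the real hyperplane arrangement defined by
the roots in $\Phi^+_\la$.
\end{Corollary}

\begin{proof}
By the lemma, $M^x(\la)$ determines and is determined by
$\Phi^+_\la \cap x\Phi^-$. This set records the region containing $x\rho$.
\end{proof}

\phantomsubsection{Primes of height two}
The next lemma is the only place in which we assume that $\g$ is simply laced.

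\begin{Lemma}\label{heighttwo}
Assume that $\g$ is simply laced. Let $\wt M$ be a lattice lifting a module $M$
with $\ext^2(M,M) = 0$. For each prime $\p$ of height two, there exists $x \in W$
such that $\wt M_\p = \wt M^x(\la)_\p$.
\end{Lemma}

\begin{proof}
Let $\Psi := \Phi_\la^+ \cap \Phi_\p$. By Lemma~\ref{signs}, we need
$S(\wt M) \cap \Psi$ to have the form $\Psi \cap x\Phi^-$. If $\Psi$ is linearly
independent, every subset has this form. Otherwise $\Phi_\p$ is of type $A_2$ and
$\Psi = \{\al,\be,\ga\}$ with $\ga = \al+\be$. Then the only subsets not of this
form are $\{\ga\}$ and $\{\al,\be\}$. They are exchanged by duality, so it
suffices to derive a contradiction from $S(\wt M) \cap \Psi = \{\ga\}$.

Localise everything at $\p$, and indicate reduction to $\kappa := \kappa(\p)$ by a
subscript. Set $\wt\De := \wt\De(\la)$ and $\wt\De' := \wt\De(s_\ga\cdot\la)$.
With respect to $\Phi_\p$, the weight $\la$ is dominant and regular and
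$s_\ga\cdot\la$ is antidominant. So $\wt\De$ is projective and $\De'_\kappa$ is
irreducible.

The quotient $X := \wt M / \wt\De$ has projective dimension at most one over
$R_\p$, so the maximal ideal is not associated to it. Its only non-zero
localisation at a prime of height one is at $(\ga^\vee)$, where it is the Verma
module of highest weight $s_\ga\cdot\la$ over the residue field. It follows that
$X$ is annihilated by $\ga^\vee$ and is free over the discrete valuation ring
$R_\p/(\ga^\vee)$. A generator of its highest weight space defines a map
$\wt\De'/\ga^\vee\wt\De' \rightarrow X$. As $\De'_\kappa$ is irreducible and the
ranks agree, this is an isomorphism. We obtain an exact sequence
\begin{equation}\label{ses}
0 \longrightarrow \wt\De \longrightarrow \wt M \longrightarrow
\wt\De'/\ga^\vee\wt\De' \longrightarrow 0.
\end{equation}

Apply $\hom_{\wt A_\p}(?,M_\kappa)$. Since $\wt\De$ is projective and $\ga^\vee$
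acts as zero on $M_\kappa$, we get
$$
\ext^2(M_\kappa,M_\kappa) \cong
\ext^2_{\wt A_\p}(\wt\De'/\ga^\vee\wt\De', M_\kappa) \twoheadrightarrow
\ext^2(\De'_\kappa, M_\kappa).
$$
On the other hand, (\ref{ses}) shows that the cone of
$\De_\kappa \rightarrow M_\kappa$ is $\De'_\kappa \oplus \De'_\kappa[1]$. Verma
modules have no higher self-extensions, so
$$
\ext^2(\De'_\kappa, M_\kappa) \cong \ext^2(\De'_\kappa,\De_\kappa).
$$

The algebraic closure of $\kappa$ is abstractly isomorphic to $\C$, and by
\cite{So} a regular block depends only on its integral Weyl group. So the last
space has the dimension of $\ext^2(\De(w_0\cdot 0),\De(0))$ for
$\mathfrak{sl}_3$. In the Koszul grading there, the $i$th term of the minimal
projective resolution of $\De(w_0\cdot 0)$ is the sum of the $P_z\langle i\rangle$
with $\ell(z) = 3-i$, and $L_z$ occurs once in $\De(0)$, in degree $\ell(z)$. The
terms of the complex computing $\ext$ thus lie in distinct internal degrees, and
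$\ext^2$ has dimension two. Hence $\ext^2(M_\kappa,M_\kappa) \neq 0$,
contradicting (\ref{semi}).
\end{proof}

\phantomsubsection{From local to global}
We now show that nondegeneracy can be tested at primes of height at most two. The
reason is the bound in Lemma~\ref{facts}(i), which does not depend on the rank of
$\g$.

\begin{Theorem}\label{nondeg}
Let $\wt M$ be a lattice lifting $M$. Assume one of the following:
\begin{itemize}
\item[(a)] $\ext^2(M,\Theta M) = 0$;
\item[(b)] for each prime $\p$ of height two, $\wt M_\p = \wt M^x(\la)_\p$ for
some $x \in W$.
\end{itemize}
Then $M$ is nondegenerate.
\end{Theorem}

\begin{proof}
Since $\Theta P(\mu_-)$ is projective and injective, it is a direct sum of some
number $m$ of copies of $P(\mu_-)$. By (D3) and adjunction, there is a natural
isomorphism $f\Theta X \cong (fX)^{\oplus m}$ of $R$-modules for all
$\wt A$-modules $X$. The module $V$ is irreducible over $\wt A \otimes_R Q$ and
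$fV$ is one dimensional, so applying $f$ defines an injection
$$
v:\hom(V,\Theta V) \hookrightarrow \hom_Q(fV,(fV)^{\oplus m}) = Q^m.
$$
Let $H := v^{-1}(R^m)$. For any lattice $\wt N$, the $R$-module $f\wt N$ is free
of rank one, hence $\hom(\wt N,\Theta\wt N) \subseteq H$. Moreover its reduction
$N$ is nondegenerate if and only if the analogous map
$\hom(N,\Theta N) \rightarrow \C^m$ is injective.

\vspace{1mm}
\noindent
{\em Step one: for $\wt N = \wt M^x(\la)$, we have
$R\hom(\wt N,\Theta\wt N) = H$, and $v(H)$ is a direct summand of $R^m$.}
By (\ref{easy}), the minimal complex is concentrated in degree zero. So
$\hom(\wt N,\Theta\wt N)$ is free, with reduction $\hom(N,\Theta N)$. As $N$ is
nondegenerate, $v$ maps this free module onto a direct summand of $R^m$. It also
spans $\hom(V,\Theta V)$ over $Q$, so it equals $H$.

\vspace{1mm}
\noindent
{\em Step two: if $C$ is the minimal complex for $R\hom(\wt M,\Theta\wt M)$, then
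$H^0(C) = H$ and this is a direct summand of $C^0$.}
Both $\wt\De(\la)$ and $\wt\nabla(\la)$ are among the lattices of step one. By
(\ref{heightone}), the reflexive modules $H^0(C)$ and $H$ agree at all primes of
height one, so they are equal. The composition
\begin{equation}\label{comp}
H \otimes_R \C \longrightarrow C^0 \otimes_R \C = \hom(M,\Theta M)
\longrightarrow \C^m
\end{equation}
is injective by step one. Hence $H \rightarrow C^0$ is a split injection.

\vspace{1mm}
\noindent
{\em Step three: the complex $C' := C/H$ is exact.}
Let $k := 1$ in case (a) and $k := 2$ in case (b). By step two and
Lemma~\ref{facts}(i), $C'$ is a complex of finite free modules in degrees
$0,\dots,k$. By step one, together with (\ref{heightone}) and in case (b) the
hypothesis, it is exact at every prime of height at most $k$. Suppose it is not
exact, and localise at a minimal prime of the support of its cohomology. We get a
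complex of free modules of length at most $k$, with non-zero cohomology of finite
length, over a regular local ring of dimension greater than $k$. By the
acyclicity lemma of Peskine and Szpiro \cite{PS}, it is a free resolution of its
last cohomology module. But a non-zero module of finite length has projective
dimension equal to the dimension of the ring, a contradiction.

\vspace{1mm}
The differentials of $C'$ vanish modulo the maximal ideal, so step three forces
$C' = 0$. Thus the first map in (\ref{comp}) is bijective, and the second is
injective.
\end{proof}

\section{The classification}

\begin{proof}[Proof of Theorem~\ref{main}]
By (\ref{easy}), (i) implies all the other conditions, and clearly (iii) implies
(iv). So assume either that (ii) holds, or that $\g$ is simply laced and (iv)
holds. As $M$ is indecomposable, it lies in a single block $\cO_\mu$.

In both cases $\ext^2(M,M) = 0$, so $M$ has a lift $\wt M$. By (\ref{semi}), the
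semisimple module $\wt M \otimes_R Q$ has a one dimensional endomorphism algebra.
It is therefore a Verma module, of highest weight $\la$ say. So $M$ has the
character of $\De(\la)$, and we may take $\wt M$ to be a lattice.

The functor $\Theta$ is a summand of tensoring with some finite dimensional
module. So hypothesis (a) of Theorem~\ref{nondeg} holds in the first case.
Hypothesis (b) holds in the second case by Lemma~\ref{heighttwo}. Hence $M$ is
nondegenerate. By Theorem~\ref{untwist}, $eM \cong eM^x(\la)$ for some $x \in W$.
Finally $M \cong M^x(\la)$ by Proposition~\ref{extend}.
\end{proof}

\begin{Remark}\label{sharp}\rm
Let $\g$ be of type $B_2$ or $G_2$, let $m$ be $4$ or $6$ respectively, and
suppose the stabiliser of $\mu$ has order two. By \cite{So}, $A$ is the
endomorphism algebra of the sum of $m$ non-isomorphic indecomposable modules over
$\C[x]/(x^m)$, that is, the Auslander algebra. The same is true for a block of
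$\mathfrak{sl}_m$ with stabiliser $S_{m-1}$. In either case the sets $\Phi_\la^+$
have sizes $0,1,\dots,m-1$. For $\mathfrak{sl}_m$ they are linearly independent,
so Theorem~\ref{main} and Corollary~\ref{count} give $2^m-1$ exceptional modules,
in agreement with \cite{HP}. For $\g$ they lie in a plane, so there are only
$m^2-m+1$ twisted Verma modules. Thus (iii) does not imply (i) in these types.
\end{Remark}

\begin{Corollary}
Let $\g$ be of any type. Let $F$ be a triangulated autoequivalence of
$D^b(\cO_0)$ such that $F\theta \cong \theta F$ for all projective endofunctors
$\theta$, and such that $F\De(0)$ is a module. Then there exist $x,y \in W$ with
$FP \cong T_xT_yP$ for all projective modules $P$.
\end{Corollary}

\begin{proof}
The module $M := F\De(0)$ satisfies $\End(M) = \C$ and
$$
\ext^2(M,\theta M) \cong \ext^2(\De(0),\theta\De(0)) = 0.
$$
So $M \cong T_xT_y\De(0)$ for some $x,y$, by Theorem~\ref{main}. Every projective
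module has the form $\theta\De(0)$, and the result follows from (T1).
\end{proof}

\section{Linear complexes}

Let $K$ be a finite dimensional Koszul algebra of finite global dimension. A
bounded complex of finitely generated graded projective $K$-modules is
{\em linear} if its term in cohomological degree $-i$ is generated in degree $i$.
We call it {\em exceptional} if it is exceptional after forgetting the grading.
Koszul duality is an equivalence of graded derived categories under which linear
complexes correspond to graded modules over the Koszul dual algebra
\cite{BGS, MOS}. It identifies the sums of morphism spaces over all homological
and internal shifts. A finite dimensional indecomposable module $M$ with
$\ext^1(M,M) = 0$ has a grading, unique up to shift. So exceptional linear
complexes over $K$, up to isomorphism and shift, are in bijection with exceptional
modules over the Koszul dual.

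\phantomsubsection{Khovanov's diagram algebra}
Let $\La$ be a block of weights in the sense of \cite{BS2}, with $r$ vertices
labelled $\vee$ and $n-r$ labelled $\wedge$. For $\la \in \La$, let $G(\la)$ be
the graph on these $n$ vertices in which each $\vee$ is joined to every $\wedge$
to its right.

\begin{Theorem}
Up to isomorphism and shift, the exceptional linear complexes of projective
$K_\La$-modules are in bijection with the pairs consisting of a weight
$\la \in \La$ and an acyclic orientation of $G(\la)$. Their number equals the
number of positroid cells in the Grassmannian of $r$-planes in $\C^n$.
\end{Theorem}

\begin{proof}
By \cite{BS2}, $K_\La$ is Koszul. By \cite{BS3}, its module category is the
principal block of parabolic category $\cO$ for $\mathfrak{sl}_n$ with parabolic
Weyl group $S_r \times S_{n-r}$. So, by \cite[Theorem 1.1.3]{BGS}, its Koszul dual
describes a block $\cO_\mu$ in which $\mu+\rho$ has $r$ coordinates equal to one
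number $a$ and $n-r$ equal to a smaller number $b$. Identify $W\cdot\mu$ with
$\La$ by recording the coordinates $a$ and $b$ of $\la+\rho$ as $\vee$ and
$\wedge$. Then $\Phi^+_\la$ is the edge set of $G(\la)$, and the regions of the
resulting arrangement correspond to acyclic orientations. The first statement now
follows from Theorem~\ref{main} and Corollary~\ref{count}.

The graphs $G(\la)$ are the bipartite graphs attached to the Young diagrams inside
an $r \times (n-r)$ rectangle. Postnikov \cite[$\S$24]{P} showed that such a graph
has as many acyclic orientations as there are positroid cells in the corresponding
Schubert cell. This gives the second statement.
\end{proof}

For example, when $r = 2$ and $n = 4$ there are $1+2+4+4+8+14 = 33$ such
complexes. Six of them are the resolutions of cell modules from \cite{BS2}.

\phantomsubsection{Mikado braids}
Let $\mathcal S$ be the monoidal category of graded Soergel bimodules for $W$, and
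let $F_x \in K^b(\mathcal S)$ be the Rouquier complex of the positive lift of
$x \in W$. The complexes $F_xF_y^{-1}$ are the Rouquier complexes of the
{\em Mikado braids}. The set of these braids is stable under inversion, reversal of
words and diagram automorphisms.

For $F \in K^b(\mathcal S)$, let $\overline F := F \otimes_{S(\h)} \C$. By
\cite{So}, we can regard this as a complex of graded projective modules in
$\cO_0$. We call $F$ {\em linear} if $\overline F$ is isomorphic to a linear
complex. Rouquier complexes of Mikado braids are linear, in the usual
normalisation \cite{G}.

\begin{Theorem}
Assume that $\g$ is simply laced. Every invertible linear object of
$K^b(\mathcal S)$ is isomorphic, up to shifts, to $F_xF_y^{-1}$ for some
$x,y \in W$.
\end{Theorem}

\begin{proof}
Let $F$ be such an object. Its self-morphisms, summed over all shifts, are those
of the unit object, namely $S(\h)$ in cohomological degree zero. Morphism spaces
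between Soergel bimodules are free over $S(\h)$ and specialise to the morphism
spaces between Soergel modules. Hence $\overline F$ is an exceptional linear
complex.

The block $\cO_0$ is Koszul self-dual \cite{So, BGS}. By Theorem~\ref{main},
$\overline F$ corresponds to a twisted Verma module, which by (T1) and (T3) can be
written as $T_xT_y^{-1}L_{w_0}$. Up to shifts and the symmetries just mentioned,
Koszul duality takes $L_{w_0}$ to the dominant Verma module, and takes twisting
functors to shuffling functors, that is, to tensoring with Rouquier complexes
\cite[$\S$6]{MOS}. Therefore $\overline F \cong \overline G$, where $G$ is a shift
of the Rouquier complex of a Mikado braid.

It follows that $\overline{G^{-1}F} \cong \C$. Specialisation takes minimal
complexes to minimal complexes, and takes non-isomorphic indecomposable Soergel
bimodules to non-isomorphic indecomposable modules. So the minimal complex of
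$G^{-1}F$ is the unit object, and $F \cong G$.
\end{proof}

\end{document}
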